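\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\te}{\theta}
\newcommand{\Ga}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}

\title[Blow-up of all near-minimizers]{Finite time blow-up of all near-minimizers for equivariant wave maps and Yang--Mills fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

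\begin{abstract}
We study $2$-equivariant wave maps into $\Sp^2$ and $SO(4)$-equivariant Yang--Mills fields in $1+4$ dimensions, in classes of data on which the energy does not attain its infimum. We prove that \emph{every} solution with energy close to the infimum blows up in finite time, both forward and backward.

On the unit ball this holds for all Dirichlet boundary values at or beyond the endpoint of the soliton, and this range is sharp. The result is a hyperbolic counterpart of the theorem of Chang, Ding and Ye, although the heat flows associated with our two equations are global. On $\R^{1+2}$ it holds for all $2$-equivariant wave maps whose polar angle tends to $n\pi$ with $n\ge2$. We assume no regularity beyond finite energy and impose no sign on the initial velocity. The proof rests on a monotonicity formula which holds one derivative below the energy.
\end{abstract}

\maketitle

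\section{Introduction}

Wave maps $U:\R^{1+2}\to\Sp^2$ and Yang--Mills connections $A$ on $\R^{1+4}$, with curvature $F_{\al\be}$, are the formal critical points of the actions
\[
\int_{\R^{1+2}}\p^\al U\cdot\p_\al U\,dt\,dx,\qquad \int_{\R^{1+4}}\langle F^{\al\be},F_{\al\be}\rangle\,dt\,dx .
\]
In these dimensions scaling preserves the conserved energy. Both equations have static solutions of finite energy, namely harmonic spheres and instantons, and singularities form when one of these shrinks to a point. In this paper we give conditions on the energy and the topology of the data which force this to happen.

\subsection{The equivariant equations}
We consider wave maps of the form
\[
U=(\sin\psi\cos2\omega,\ \sin\psi\sin2\omega,\ \cos\psi),
\]
where $(r,\omega)$ are polar coordinates, and $so(4)$-valued connections of the form $A^{ij}_\al=(\de^i_\al x^j-\de^j_\al x^i)(1+\psi)/r^2$. In both cases $\psi=\psi(t,r)$ solves
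\begin{equation}\label{eq}
\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{f(\psi)}{r^2}=0,\qquad f=GG',\qquad \psi(t,0)=q_-,
\end{equation}
see \cite{RR}. The function $G$, its consecutive zeros $q_\pm$, and the static solution $Q$ which joins them are
\[
\begin{array}{llll}
\text{(WM)}\quad & G(\psi)=2\sin\psi,\quad & q_-=0,\ q_+=\pi,\quad & Q(r)=2\arctan r^2,\\[3pt]
\text{(YM)} & G(\psi)=1-\psi^2, & q_\pm=\pm1, & Q(r)=(r^2-1)/(r^2+1).
\end{array}
\]
The energy in the ball of radius $\rho$ has the Bogomolny factorization
\begin{equation}\label{bog}
\begin{aligned}
\E_0^\rho(\psi)&:=\int_0^\rho\Big(\psi_t^2+\psi_r^2+\frac{G(\psi)^2}{r^2}\Big)r\,dr\\
&=\int_0^\rho\Big(\psi_t^2+\Big(\psi_r-\frac{|G(\psi)|}{r}\Big)^2\Big)r\,dr+\E_{\psi(t,\rho)},
\qquad \E_b:=2\int_{q_-}^b|G|.
\end{aligned}
\end{equation}
In particular $\E(Q)=\E_{q_+}$.

Let $\|g\|_H^2=\int_0^\rho(g_r^2+r^{-2}g^2)\,r\,dr$. By a \emph{solution on $I\times(0,\rho]$}, where $I$ is an interval, we mean a distributional solution of \eqref{eq} with
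\[
(\psi-q_-,\psi_t)\in C^0\big(I;H\times L^2(r\,dr)\big).
\]
The Cauchy problem is locally well-posed in the energy space, the energy is conserved, and breakdown occurs only through concentration at $r=0$; see \cite{STZ,St,CKM}. By finite speed of propagation this theory carries over to the Dirichlet problem on a ball, since near the boundary \eqref{eq} is a semilinear wave equation in one space dimension.

Struwe \cite{St} showed that a singular equivariant wave map bubbles off a harmonic map, and Jendrej and Lawrie \cite{JL2} proved soliton resolution in every equivariance class. These results do not decide whether a given solution blows up. The known singular solutions come from constructions. After the formal analysis of Bizo\'n, Ovchinnikov and Sigal \cite{BOS}, they were obtained by Krieger, Schlag and Tataru \cite{KST,KST2}, by Rodnianski and Sterbenz \cite{RS}, and by Rapha\"el and Rodnianski \cite{RR}. The last work covers both of our equations. It produces a set of data which is open in an $H^2$-type topology and consists of perturbations of a soliton that is already shrinking. For (WM), singularities with several bubbles were recently built in \cite{JK,KP}, and Jendrej, Yin and Zhao \cite{JYZ} showed that the radiation left by a singularity is never smooth.

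For the harmonic map heat flow, by contrast, there is a classical criterion. Consider corotational maps from the disc with boundary angle $b$. If $b\ge\pi$ there is no harmonic map in this class; for $b=\pi$ this is a case of Lemaire's theorem \cite{Le}. Chang, Ding and Ye \cite{CDY} proved that the flow blows up in finite time when $b>\pi$, while Chang and Ding \cite{CD} proved that it is global when the angle stays in $[-\pi,\pi]$. Both proofs use the maximum principle. It is natural to ask whether the absence of a static solution also forces blow-up for the hyperbolic equations. Here there is neither a comparison principle nor dissipation, and on a bounded domain the radiation cannot escape. We show that it does, for energies near the infimum.

\subsection{Blow-up on the ball}
We impose $\psi(t,1)=b>q_-$. The infimum of the energy in this class is $\E_b$, as one sees from \eqref{bog} by joining widely separated solutions of $r\psi_r=|G(\psi)|$. It is attained if and only if $b<q_+$.

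\begin{thm}[Blow-up on the ball]\label{ball}
Consider \textup{(WM)} or \textup{(YM)}, and let $b\ge q_+$. There exists $\de=\de(b)>0$ with the following property. If $\psi$ is a solution on $I\times(0,1]$ with $\psi(t,1)=b$ and with conserved energy
\[
\E_0^1(\psi)<\E_b+\de,
\]
then $I$ is bounded. In other words, every such solution blows up in finite time in both time directions. If $b>q_+$, the length of $I$ is bounded by a constant depending only on $b$.
\end{thm}

\begin{rem}
The range of $b$ is sharp. For $q_-<b<q_+$ a rescaling of $Q$ is a global solution with energy $\E_b$.
\end{rem}

\begin{rem}
The endpoint $b=q_+$ corresponds to wave maps which are constant on the boundary circle, and to Yang--Mills fields which are flat along the boundary sphere and carry the charge of the instanton. The heat flows associated with (WM) and (YM) on the ball never blow up in finite time, by Samuelian \cite{Sa} and by Schlatter, Struwe and Tahvildar-Zadeh \cite{SSTZ}. Thus the reversible equations are singular where the dissipative ones are not.
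\end{rem}

\begin{rem}
The data in Theorem~\ref{ball} form a nonempty open subset of the energy space, and they include smooth data. The soliton may be expanding initially. The radiation may be spread over arbitrarily many scales, and its energy may be much larger than the kinetic energy of the soliton.
\end{rem}

\subsection{Blow-up on Minkowski space}
On the whole plane, the classes $\psi(t,\infty)=n\pi$ with $n\ge2$ contain no harmonic map. The infimum of the energy in such a class is $\E_{n\pi}=n\E(Q)$.

\begin{thm}[Blow-up on $\R^{1+2}$]\label{plane}
Consider \textup{(WM)}. There exist absolute constants $\de,C>0$ with the following property. Let $n\ge2$, and let $\psi$ be a finite energy solution on $I\times(0,\infty)$, $0\in I$, with
\[
\psi(t,0)=0,\qquad\psi(t,\infty)=n\pi,\qquad \E_0^\infty(\psi)<n\E(Q)+\de .
\]
Then $|I|\le Cr_*$, where $r_*$ is the first radius at which $\psi(0,r)=3\pi/2$. In particular, $\psi$ blows up in finite time in both time directions.
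\end{thm}

Both theorems follow from a local statement, in which no boundary condition is imposed.

\begin{thm}[Local blow-up criterion]\label{local}
Consider \textup{(WM)} or \textup{(YM)}. There exist $\de_0,C_0>0$ with the following property. Let $\psi$ be a solution on $I\times(0,1]$ such that
\begin{equation}\label{hyp}
\psi(t,1)\ge q_+\quad\text{and}\quad\E_0^1(\psi(t))\le\E(Q)+\de_0\qquad\text{for all }t\in I.
\end{equation}
Then $I$ is bounded. If moreover $\psi(t,1)\ge q_++d_0$ on $I$ for some $d_0>0$, then $|I|\le C_0d_0^{-1/2}$.
\end{thm}

\begin{rem}
The proof uses that $Q$ approaches $q_+$ like $r^{-2}$. We do not treat wave maps in the equivariance classes $k=1$ and $k\ge3$, and we do not determine the optimal value of $\de$.
\end{rem}

\subsection{Remarks on the proofs}
Under \eqref{hyp} the solution stays close to a soliton of small scale $\la(t)$. Formally, $\ddot\la=-a(t)\la-c\la^3$ with $c>0$, where $a(t)$ measures the radiation and the boundary value. The collapse rate $\be=-\dot\la/\la$ then obeys the Riccati equation
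\[
\dot\be=\be^2+c\la^2+a(t).
\]
The part of $a$ due to the radiation is not small compared with the other terms, and at our regularity it is only a distribution. To leading order, however, it is a time derivative. We absorb it into $\be$ and must then show that the quadratic effect of the radiation has a good sign at every frequency. An error of the size of the energy of the radiation would be too large. We therefore work one derivative below the energy, with the partial integrals $m$ of the momentum defined in \eqref{mdef}. The outcome is a functional $\PP$, a substitute for $\be$, which satisfies a genuine Riccati inequality (Proposition~\ref{mono}).

The following earlier ideas enter the argument.
\begin{itemize}
\item The decomposition of near-minimizers in Lemma~\ref{mod} is a version on the ball of the one due to C\^ote \cite{Co}.
\item Rodnianski and Sterbenz \cite{RS} and Rapha\"el and Rodnianski \cite{RR} factorize the linearized operator and exploit the repulsivity of the conjugate operator; see also \cite{HK}. Inequality \eqref{rep} is a form of this repulsivity. Those works differentiate the radiation, whereas we integrate it.
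\item Correcting a modulation parameter by a virial term goes back to Rapha\"el and Szeftel \cite{RSz}. It was developed for wave equations by Jendrej \cite{J} and by Jendrej and Lawrie \cite{JL1}.
\end{itemize}
The proofs below are self-contained.

\subsection{Structure of the paper}
In Section~\ref{prelim} we modulate the solution and rewrite \eqref{eq} as a first order system. Section~\ref{sec:mono} contains the monotonicity formula. In Section~\ref{sec:proofs} we deduce Theorem~\ref{local}, and from it Theorems~\ref{ball} and~\ref{plane}.

\subsection{Notation and conventions}
We use the variables
\[
x=\log r\in(-\infty,0],\qquad y=x-\log\la(t),
\]
and from now on regard $Q$ as a function of $y$. Unless a domain is indicated, integrals are over $x\in(-\infty,0)$ with respect to $dx$, and $\|\cdot\|$ is the corresponding $L^2$ norm. Thus $H=H^1(dx)$. A prime on a function of $y$ denotes $d/dy$, and a dot denotes $d/dt$. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$, and the constants $c,C>0$, are absolute in Sections~\ref{prelim} and~\ref{sec:mono} unless stated otherwise.

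\section{Preliminaries}\label{prelim}

\subsection{Properties of the soliton}
Equation \eqref{eq} reads $e^{2x}\psi_{tt}=\psi_{xx}-f(\psi)$, and $Q'=G(Q)$. Set
\[
\phi=Q',\qquad B=\phi'/\phi=G'(Q),\qquad \mu=e^{2y}\phi^2,\qquad V=f'(Q)=B'+B^2 .
\]
Explicitly,
\[
\begin{array}{llll}
\text{(WM)}\quad&\phi=2\operatorname{sech}2y,\quad& B=-2\tanh2y,\quad& B'=-\phi^2,\\[3pt]
\text{(YM)}&\phi=\operatorname{sech}^2y,& B=-2\tanh y,& B'=-2\phi .
\end{array}
\]
In both cases
\begin{equation}\label{asym}
\phi\simeq e^{-2|y|},\qquad 0<2\pm B\lesssim e^{\mp2y},\qquad |B|\ge\tfrac32\ \text{ for }|y|\ge1,
\end{equation}
and $q_+-Q\simeq e^{-2y}$ for $y\ge0$. The quotient $B'/\mu$ equals $-e^{-2y}$ for (WM) and $-\frac12(1+e^{-2y})^2$ for (YM). Hence
\begin{equation}\label{rep}
\tfrac12\,(B'/\mu)'\ge e^{-2y}.
\end{equation}

\subsection{Modulation}
Fix a nonzero function $\omega\in C_0^\infty((-1,1))$ with $\omega\ge0$. For $\psi$ as in Theorem~\ref{local}, let $d(t)\ge0$ be the difference between the value of $\psi$ at $r=1$ and $q_+$.

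\begin{lem}\label{mod}
For every small $\e>0$ there exists $\de_0>0$ such that the following holds. If $\psi$ satisfies \eqref{hyp}, then there is $\la\in C^1(I;(0,\infty))$ such that $g:=\psi-Q(y)$ satisfies
\begin{equation}\label{small}
\int\omega(y)\,g=0,\qquad \|g\|_{H^1}+\|g\|_{L^\infty}+\|e^x\psi_t\|+\la+\sqrt d\le\e .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{bog} and \eqref{hyp}, the quantities $\|e^x\psi_t\|$, $\|\psi_x-|G(\psi)|\|$ and $d$ tend to zero with $\de_0$, uniformly in $t$.

Let $u_n$ be time slices of solutions satisfying \eqref{hyp} with $\de_0=1/n$. Choose $x_n<0$ with $u_n(x_n)=Q(0)$, and let $v_n=u_n(\cdot+x_n)$. The $v_n$ are uniformly bounded, and $v_n'=|G(v_n)|+o_{L^2}(1)$. By Gronwall's inequality, $v_n-Q\to0$ in $H^1$ on bounded subsets of the domain of $v_n$. Since $v_n(|x_n|)\ge q_+>Q$, it follows that $x_n\to-\infty$.

Consequently the energy of $v_n$ outside $[-L,L]$ is at most $o_L(1)+o_n(1)$. The energy on an interval $[s,s']$ is at least $2\big|\int_{v_n(s)}^{v_n(s')}|G|\big|$. Thus $v_n$ is uniformly close to $q_-$ to the left of $-L$ and to $q_+$ to the right of $L$. There we have $|G(v_n)|\simeq|v_n-q_\mp|$, so the energy controls the $H^1$ norm of $v_n-q_\mp$. We conclude that $\|u_n-Q(\cdot-x_n)\|_{H^1}\to0$.

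Hence, for small $\de_0$, each $\psi(t)$ is $o(1)$-close in $H^1$ to some $Q(\cdot-s_0)$ with $e^{s_0}=o(1)$, and $s_0$ is determined up to $o(1)$. Near $s_0$ the function
\[
s\mapsto\int\omega(x-s)\big(\psi-Q(x-s)\big)
\]
has derivative $\int\omega\phi+o(1)$, and at $s_0$ its value is $o(1)$. We let $\log\la(t)$ be its unique zero near $s_0$. Since $t\mapsto\psi(t)$ is $C^1$ with values in $L^2_{\rm loc}$, the implicit function theorem gives $\la\in C^1$.
\end{proof}

In the rest of this section and in Section~\ref{sec:mono} we assume \eqref{small} with $\e$ sufficiently small.

\subsection{The first order system}
Let $\be=-\dot\la/\la$. Then $\p_ty=\be$ and $g_t=\psi_t-\be\phi$. Define
\begin{equation}\label{mdef}
\ga=\frac g\phi,\qquad m(t,x)=\int_{-\infty}^xe^{2y}\phi\,\psi_t,\qquad \Ga=\frac{\phi^2}{\la^2},\qquad w=\frac{\la}{\sqrt\phi}.
\end{equation}
Here and below, the integrand of $\int_{-\infty}^x$ is evaluated at the integration variable. Note that
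\[
w\simeq\la e^{-y}\ \text{ for }y\le3,\qquad w\simeq e^x\ \text{ for }y\ge0 .
\]
By Cauchy--Schwarz and \eqref{small}, $|m|\lesssim\e\la^{-1}\min(1,e^{3y})$. All errors will be measured by
\begin{equation}\label{Ddef}
\D:=\|g/w\|^2+\int\big(e^{-4y}+e^{-2y}+e^{2x}\big)m^2+\la^2+d .
\end{equation}
We single out two parts of $\D$:
\[
F:=\int e^{-2y}m^2,\qquad D_c:=\la^{-2}\int_{|y|\le1}g^2 .
\]

\begin{lem}\label{sys}
Let $N=f(Q+g)-f(Q)-Vg$. Then
\begin{equation}\label{system}
m_t=\Ga\ga_x+R,\qquad \ga_t=\frac{m_x}{\mu}-\be-\be B\ga,
\end{equation}
where
\begin{equation}\label{Rdef}
R:=\int_{-\infty}^x\big(\be(2+B)m_x-w^{-2}N\big).
\end{equation}
Moreover $|\be|\lesssim\sqrt F$.
\end{lem}

\begin{proof}
The second equation follows from $\psi_t/\phi=m_x/\mu$. For the first, note that $\phi(g_{xx}-Vg)=(\phi^2\ga_x)_x$ and $(e^{2y}\phi)'=(2+B)e^{2y}\phi$. Hence
\[
\p_tm_x=\la^{-2}\phi\,(g_{xx}-Vg-N)+\be(2+B)m_x=\p_x(\Ga\ga_x+R)
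\]
in the sense of distributions. So $m_t-\Ga\ga_x-R$ is independent of $x$. Testing against a bump function translated to $x=-\infty$ shows that it vanishes.

Finally, we differentiate the orthogonality condition in \eqref{small} and find
\[
\be\Big(\int\omega\phi-\int\omega'g\Big)=\int\omega\psi_t=-\int(\omega\phi/\mu)'\,m=O(\sqrt F).\qedhere
\]
\end{proof}

By \eqref{system}, both $m$ and $\ga$ are continuous in time with values in $H^1_{\rm loc}((-\infty,0])$, and $C^1$ with values in $L^2_{\rm loc}((-\infty,0])$. As $x\to-\infty$ we have, locally uniformly in $t$,
\[
g\to0,\qquad m=O(e^{3x}),\qquad e^{-2x}m_t\in L^2,\qquad e^x\psi_t\in L^2 .
\]
These facts justify all the differentiations in time and integrations by parts below. They also show that no boundary terms arise at $x=-\infty$.

\subsection{Weighted estimates}
Let $\chi_j=1-e^{jx}$. For a function $h$ vanishing at $-\infty$ we put
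\[
\overline h:=4\int e^{4x}h=\int\chi_4h_x .
\]
Our first approximation to the collapse rate is the average
\[
P(t):=\overline m(t),\qquad\text{which satisfies}\quad|P|\lesssim\sqrt\D .
\]
Fix a smooth function $\te=\te(y)$ with $0\le\te\le1$, $\te=0$ for $y\le0$, and $\te=1$ for $y\ge1$. Then $\|w\te\|\lesssim1$.

\begin{lem}\label{hardy}
We have
\begin{align}
\|w(m-\te P)\|+\|wm\|_{L^2(y\le3)}&\lesssim\min(\e,\sqrt\D),\label{mb}\\
\|w(R-\te\overline R)\|+\|wR\|_{L^2(y\le3)}&\lesssim\e\sqrt\D .\label{Rb}
\end{align}
\end{lem}

\begin{proof}
If $h(-\infty)=0$, then
\[
h(x)=\int_{-\infty}^xh_x,\qquad h(x)-\overline h=-\int_x^0h_x+\int e^{4x}h_x .
\]
Young's inequality gives
\[
\|e^{-y}h\|_{L^2(y\le3)}\lesssim\|e^{-y}h_x\|_{L^2(y\le3)},\qquad\|e^x(h-\overline h)\|\lesssim\|e^xh_x\| .
\]
We have $e^x\lesssim w$ everywhere, and $h-\te\overline h=(1-\te)h+\te(h-\overline h)$. Therefore
\[
\|w(h-\te\overline h)\|+\|wh\|_{L^2(y\le3)}\lesssim\|wh_x\| .
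\]
Now $wm_x=(e^{2y}\phi)^{1/2}e^x\psi_t$, so $\|wm_x\|\lesssim\e$. Since $|N|\lesssim\e|g|$, it follows that
\[
\|wR_x\|\lesssim\e|\be|+\e\|g/w\|\lesssim\e\sqrt\D .
\]
The bound by $\sqrt\D$ in \eqref{mb} follows from $w^2\lesssim\la^2e^{-2y}+e^{2x}$.
\end{proof}

\section{The monotonicity formula}\label{sec:mono}

We now correct $P$ by quadratic functionals until its derivative dominates $\D$.

\subsection{The averaged momentum}

\begin{lem}\label{Plem}
We have $\dot P=S+\overline R$, where
\begin{gather}
S\ge c(\la^2+d)-C\e\D,\qquad|S|\sqrt\D\lesssim\e\D,\label{Sb}\\
\overline R=-\be\int\chi_4B'm-\frac12\int\chi_4V'\Ga\ga^2+O(\e\D).\label{Rbar}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{system}, $\dot P=S+\overline R$ with
\[
S=4\int e^{4x}\Ga\ga_x=4\la^{-2}\phi g\,\big|_{x=0}-8\int e^{4x}(2+B)\la^{-2}\phi g .
\]
At $x=0$ we have $\phi\simeq\la^2$ and $g=d+q_+-Q\simeq d+\la^2$. So the boundary term is positive and comparable to $\la^2+d$. By \eqref{asym},
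\begin{equation}\label{top}
e^{4x}(2+B)\lesssim\la^2e^{2x},\qquad\phi\lesssim\la^2e^{-2x}.
\end{equation}
The last integral in $S$ is therefore bounded by $C\int e^{2x}\phi|g|\lesssim\la^2\|g/w\|$. Since $\la^2+d\le\min(\e^2,\D)$, this proves \eqref{Sb}.

Next, $\overline R=\int\chi_4R_x$. An integration by parts gives
\[
\be\int\chi_4(2+B)m_x=-\be\int\chi_4B'm+4\be\int e^{4x}(2+B)m,
\]
and the last term is $O(\la^2\D)$ by \eqref{top}. Finally, $V'=f''(Q)\phi$, so Taylor's formula gives
\[
w^{-2}N=\tfrac12V'\Ga\ga^2+O(\e g^2/w^2).
\]
This proves \eqref{Rbar}.
\end{proof}

\subsection{A Morawetz correction}
Let $a_0=-B'>0$, and fix a smooth function $a_1(y)$ with
\[
a_1=-e^{2y}\ \text{ for }y\le-1,\qquad a_1=\mu\ \text{ for }y\ge1 .
\]
The explicit formulas show that for $a=a_0$ and $a=a_1$,
\begin{equation}\label{ab}
|a|\lesssim\phi,\qquad|(a/\phi)'|\lesssim e^{-2|y|},\qquad|(a/\mu)'|\lesssim e^{-2y}\ \text{ for }y\ge0 .
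\end{equation}
For a constant $\ka\in(0,1]$ to be chosen, set
\[
\al=\chi_4a_0+\ka\chi_2a_1,\qquad\sigma(t)=\int\te\al\ga .
\]
The term with $a_0$ will cancel the two indefinite terms in \eqref{Rbar}. The term with $a_1$ will control $g$ away from the core of the soliton.

\begin{lem}\label{Mlem}
We have $|\sigma|+|\dot\sigma|\lesssim\sqrt\D$, and
\[
\ddt\Big(P+\int\al m\ga\Big)-\sigma\dot P\ge c(\la^2+d)+F+\ka\Sigma-C\ka(F+D_c)-C\e\D,
\]
where
\[
\Sigma=\int_{y\ge1}\big(\mu\Ga\ga^2+e^{2x}m^2\big)+\int_{y\le-1}\big((1+B)\la^{-2}\mu\ga^2-B\phi^{-2}m^2\big).
\]
\end{lem}

\begin{proof}
Since $\al/\phi$ is bounded, $|\sigma|\lesssim\|w\te\|\,\|g/w\|\lesssim\sqrt\D$. Using $g_t=\phi\,(m_x/\mu-\be)$ and the fact that $\al=0$ at $x=0$, we find
\[
\dot\sigma=-\int(\te\al/\mu)_x\,m-\be\int\te\al+\be\int\big(\chi_4(\te a_0/\phi)'+\ka\chi_2(\te a_1/\phi)'\big)g .
\]
By \eqref{ab}, $|(\te\al/\mu)_x|\lesssim e^{-2|y|}+e^{2x}$. Hence $|\dot\sigma|\lesssim\sqrt\D$.

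Let $(j,a)$ be $(4,a_0)$ or $(2,a_1)$. By \eqref{system} and integration by parts,
\begin{equation}\label{vir}
\begin{aligned}
\ddt\int\chi_ja\,m\ga={}&-\frac12\int\chi_j\Big((a\Ga)_x\ga^2+(a/\mu)'m^2\Big)+\frac j2\int e^{jx}a\Big(\Ga\ga^2+\frac{m^2}{\mu}\Big)\\
&-\be\int\chi_ja\,m+\be\int\chi_j(a/\phi)'mg+\int\chi_ja\,\ga R .
\end{aligned}
\end{equation}
The fourth term is $O(\e F)$ by \eqref{ab} and Lemma~\ref{sys}. The fifth terms, with weights $1$ and $\ka$, add up to
\[
\int\al\ga R=\sigma\dot P-\sigma S+\int\frac\al\phi\,g\,(R-\te\overline R)=\sigma\dot P+O(\e\D),
\]
by \eqref{Sb} and \eqref{Rb}. It remains to examine the first three terms of \eqref{vir}.

\emph{The case $a=a_0$.} We have
\[
-(a_0\Ga)_x=(B''+2BB')\Ga=V'\Ga .
\]
Thus the $\ga^2$ part of the first term, together with the third term, cancels the two main terms of \eqref{Rbar} exactly. The second term is nonnegative. By \eqref{rep}, the $m^2$ part of the first term is at least
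\[
\int\chi_4e^{-2y}m^2=F-\la^2\int e^{2x}m^2\ge F-\la^2\D .
\]

\emph{The case $a=a_1$.} The third term is $O(F)$. In the first two terms, the region $|y|\le1$ contributes $O(F+D_c)$.

For $y\ge1$ we have $a_1/\mu=1$ and
\[
-\tfrac12(\mu\Ga)_x=-(1+2B)\mu\Ga\ge\mu\Ga .
\]
Since $\chi_2+e^{2x}=1$, this region contributes at least the first integral in $\Sigma$.

For $y\le-1$ we have $e^{2x}\le\la^2$. We may therefore replace $\chi_2$ by $1$ and drop the second term of \eqref{vir}, at a cost $O(\la^2\D)$. In this region $a_1\Ga=-\la^{-2}\mu$ and $a_1/\mu=-\phi^{-2}$. Since $\mu'=2(1+B)\mu$ and $(\phi^{-2})'=-2B\phi^{-2}$, we obtain the second integral in $\Sigma$.

Adding these estimates to Lemma~\ref{Plem} completes the proof.
\end{proof}

\subsection{Equipartition}
Two defects remain in Lemma~\ref{Mlem}: the error $D_c$, and the negative coefficient of $m^2$ in $\Sigma$. We remove both with functionals that exchange $\ga^2$ for $m^2$.

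Let $\zeta(y)\ge0$ be smooth and not identically zero, equal to $0$ for $y\ge2$, and constant for $y\le-2$. Set
\[
\ga_\zeta(t)=\frac{\int\zeta\mu\ga}{\int\zeta\mu},\qquad\Theta=\int_{-\infty}^x\zeta\mu(\ga-\ga_\zeta),\qquad\J_\zeta(t)=\int\phi^{-2}m\,\Theta .
\]
Note that $\Theta=0$ for $y\ge2$.

\begin{lem}\label{Jlem}
With constants depending only on $\zeta$, we have $|\J_\zeta|\lesssim\sqrt\D\min(\e,\sqrt\D)$ and
\[
\dot\J_\zeta=\int\zeta\phi^{-2}m^2-\la^{-2}\int\zeta\mu(\ga-\ga_\zeta)^2+O(F+\e\D).
\]
\end{lem}

\begin{proof}
We work in the region $y\le2$. There $\mu\simeq e^{6y}$ and $|\mu\ga|\simeq e^{4y}|g|$, so $|\ga_\zeta|\lesssim\min(\e,\la\|g/w\|)$. It follows that $|\phi^{-2}\Theta|\lesssim\e$, and that
\[
\frac{|\phi^{-2}\Theta|}{w}(x)\lesssim\int_{-\infty}^xe^{-3(x-x')}\frac{|g|}{w}(x')\,dx'+e^{3y}\|g/w\| .
\]
Hence $\|\phi^{-2}\Theta/w\|\lesssim\sqrt\D$. The bound on $\J_\zeta$ now follows from \eqref{mb}. Similarly, \eqref{Rb} gives $\int\phi^{-2}R\,\Theta=O(\e\D)$.

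Since $\mu\ga=e^{2y}\phi g$, we compute
\[
\Theta_t=\zeta m-\int_{-\infty}^x\zeta'm-(\be+\dot\ga_\zeta)\int_{-\infty}^x\zeta\mu+\be\int_{-\infty}^x(\zeta e^{2y}\phi)'g-\be\ga_\zeta\zeta\mu .
\]
For $y\ge2$ the left side vanishes, which shows that $\dot\ga_\zeta=O(\sqrt F)$. Since $\zeta'$ is supported in $[-2,2]$, we obtain
\[
\Theta_t=\zeta m+O(e^{4y}\sqrt F)\qquad\text{for }y\le2 .
\]
Now
\[
\dot\J_\zeta=\la^{-2}\int\ga_x\Theta+\int\phi^{-2}R\,\Theta+\int\phi^{-2}m\,\Theta_t-2\be\int B\phi^{-2}m\,\Theta .
\]
The first term equals $-\la^{-2}\int\zeta\mu(\ga-\ga_\zeta)^2$, and the second has been estimated. Because $\int_{y\le2}|m|\lesssim\sqrt F$, the third is $\int\zeta\phi^{-2}m^2+O(F)$ and the fourth is $O(\e F)$.
\end{proof}

\subsection{The Riccati inequality}
Fix smooth functions $\zeta_1,\zeta_2$ with values in $[0,1]$, as follows. The function $\zeta_1$ equals $1$ for $y\le-1$ and $0$ for $y\ge1$. The function $\zeta_2$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For a constant $K\ge1$ with $\ka K\le1$, define
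\begin{equation}\label{Wdef}
W=\int\al(m-\te P)\ga+\ka\Big(\frac94\J_{\zeta_1}-K\J_{\zeta_2}\Big),\qquad\PP=e^\sigma(P+W).
\end{equation}
By \eqref{mb} and Lemma~\ref{Jlem},
\begin{equation}\label{Wb}
|W|\lesssim\sqrt\D\min(\e,\sqrt\D).
\end{equation}
The factor $e^\sigma$ is needed because $\sigma$ may be large when the radiation occupies many scales. Thus $\sigma P$ cannot be treated as a small correction to $P$.

\begin{prop}\label{mono}
There are choices of $K$, $\ka$ and $\e$ for which $\PP\in C^1(I)$ satisfies
\begin{equation}\label{mono1}
\dot\PP\ge c\,\D\,(1+\D)^{-1/10}.
\end{equation}
Moreover,
\begin{equation}\label{ric}
\dot\PP\ge c\,\big(\min(\PP^2,|\PP|^{3/2})+d\big).
\end{equation}
\end{prop}

\begin{proof}
Since $\int\al(m-\te P)\ga=\int\al m\ga-\sigma P$, we have
\[
e^{-\sigma}\dot\PP=\ddt\Big(P+\int\al m\ga\Big)-\sigma\dot P+\ka\Big(\frac94\dot\J_{\zeta_1}-K\dot\J_{\zeta_2}\Big)+\dot\sigma W .
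\]
The last term is $O(\e\D)$ by Lemma~\ref{Mlem} and \eqref{Wb}.

We first use $\zeta_1$. For $y\le-1$ we have $\frac32\le B<2$, so
\[
1+B-\tfrac94\ge\tfrac14,\qquad\tfrac94-B\ge\tfrac14 .
\]
Also $\int\zeta_1\mu(\ga-\ga_{\zeta_1})^2\le\int\zeta_1\mu\ga^2$. Lemma~\ref{Jlem} therefore gives
\[
\Sigma+\tfrac94\dot\J_{\zeta_1}\ge\Sigma_+-C(F+D_c+\e\D),
\]
where
\[
\Sigma_+=\int_{y\ge1}\big(\mu\Ga\ga^2+e^{2x}m^2\big)+\frac14\int_{y\le-1}\big(\la^{-2}\mu\ga^2+\phi^{-2}m^2\big).
\]

Next we use $\zeta_2$. The orthogonality condition reads $\int\omega\phi\ga=0$. It implies $|\ga_{\zeta_2}|\lesssim\|\ga-\ga_{\zeta_2}\|_{L^2(|y|\le1)}$, and so
\[
D_c\lesssim\la^{-2}\int\zeta_2\mu(\ga-\ga_{\zeta_2})^2 .
\]
Lemma~\ref{Jlem} gives $-\dot\J_{\zeta_2}\ge cD_c-C(F+\e\D)$.

Combining these bounds with Lemma~\ref{Mlem}, we obtain
\[
e^{-\sigma}\dot\PP\ge c(\la^2+d)+(1-C\ka K)F+\ka(cK-C)D_c+\ka\Sigma_+-C\e\D .
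\]
Fix $K$ with $cK-C\ge1$, and then $\ka$ with $\ka K\le1$ and $C\ka K\le\frac12$. From now on the constants may depend on these choices. By \eqref{asym} and \eqref{Ddef},
\[
\D\lesssim\la^2+d+F+D_c+\Sigma_+ .
\]
So if $\e$ is small enough, then $\dot\PP\gtrsim e^\sigma\D$.

It remains to estimate $e^\sigma$. Let $r_0=(1+\D)^{-1/2}$. We split the integral defining $\sigma$ at $x=\log r_0$ and use Cauchy--Schwarz on each part:
\[
|\sigma|\lesssim\int_{y\ge0}|g|\lesssim r_0\|g/w\|+|\log r_0|^{1/2}\|g\|\lesssim1+\sqrt{\log(1+\D)} .
\]
Hence $e^{|\sigma|}\lesssim(1+\D)^{1/10}$. This gives \eqref{mono1}, and also $|\PP|\lesssim(1+\D)^{1/10}\sqrt\D$.

If $\D\le1$, then $\dot\PP\gtrsim\D\gtrsim\PP^2+d$. If $\D\ge1$, then $\dot\PP\gtrsim\D^{9/10}\gtrsim|\PP|^{3/2}+d$. This proves \eqref{ric}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We fix $\e$ as in Proposition~\ref{mono}, and the corresponding $\de_0$ from Lemma~\ref{mod}.

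\begin{proof}[Proof of Theorem~\ref{local}]
\emph{Step $1$: the case $d\ge d_0>0$.} Note that $d_0\le1$. By \eqref{ric},
\[
|I|\lesssim\int_\R\frac{dp}{\min(p^2,|p|^{3/2})+d_0}\lesssim d_0^{-1/2}.
\]

\emph{Step $2$: the sign of $\PP$ for a global solution.} We now assume only that $d\ge0$. The hypotheses are invariant under time reversal and time translation, so it suffices to rule out $[0,\infty)\subset I$.

Suppose that $[0,\infty)\subset I$. If $\PP(t_0)>0$ for some $t_0\ge0$, then \eqref{ric} forces $\PP$ to become infinite in finite time. This is impossible, since $\PP\in C^1(I)$. Hence $\PP\le0$ on $[0,\infty)$. Let $M=\min(\D,\sqrt\D)$. By \eqref{mono1},
\begin{equation}\label{int}
\int_0^\infty M\,dt\lesssim\int_0^\infty\dot\PP\,dt\le|\PP(0)|<\infty .
\end{equation}
By \eqref{Wdef} and \eqref{Wb}, we also have
\begin{equation}\label{Pup}
P=e^{-\sigma}\PP-W\le CM .
\end{equation}

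\emph{Step $3$: the scale is bounded below.} Let $I_0=\int_\R\mu\,dy$, which is finite and positive. Define
\[
Z=I_0|\log\la|+\int\chi_4e^{2y}\phi\,g .
\]
Since $\ddt|\log\la|=\be$ and $\int\chi_4m_x=P$, we have
\[
\dot Z=P+\be\Big(I_0-\int\chi_4\mu\Big)+\be\int\chi_4(2+B)e^{2y}\phi\,g .
\]
The bound $\mu\lesssim e^{-2y}$ gives $I_0-\int\chi_4\mu=O(\la^2)$. By \eqref{asym}, the last integral is bounded by
\[
C\int\phi|g|\lesssim\min(\e,\la\sqrt\D).
\]
Since $|\be|\lesssim\sqrt\D$ and $\la\le\min(1,\sqrt\D)$, it follows that $\dot Z=P+O(M)$. By \eqref{int} and \eqref{Pup}, $Z$ is bounded above on $[0,\infty)$.

On the other hand, $e^{2y}\phi\lesssim\min(1,e^{4y})$, and the region $y\ge0$ has length $|\log\la|$. So Cauchy--Schwarz gives
\[
Z\ge I_0|\log\la|-C\e\big(1+|\log\la|^{1/2}\big).
\]
Therefore $\la\ge\la_*>0$ on $[0,\infty)$. But then $M\ge\la_*^2$ for all $t\ge0$, which contradicts \eqref{int}.
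\end{proof}

\begin{proof}[Proof of Theorems~\ref{ball} and~\ref{plane}]
For $b=q_+$, Theorem~\ref{ball} is a special case of Theorem~\ref{local}. We treat the case $b>q_+$ together with Theorem~\ref{plane}, in which we write $b=n\pi$. After a time translation we may assume $0\in I$.

Choose $d_1>0$ so small that
\[
d_1\le\min(b-q_+,\pi/2),\qquad\E_{q_++2d_1}\le\E(Q)+\de_0/2,
\]
and set $T=2C_0(d_1/2)^{-1/2}$. In Theorem~\ref{plane} these are absolute constants.

Let $r_0$ be the first radius at which $\psi(0,r_0)=q_++d_1$. Then $r_0\le1$ in Theorem~\ref{ball}, and $r_0\le r_*$ in Theorem~\ref{plane}. Consider the rescaled solution
\[
\tilde\psi(t,r)=\psi(r_0t,r_0r),\qquad0<r\le1,\quad t\in\tilde I:=r_0^{-1}I .
\]
By \eqref{bog}, the conservation of energy and scale invariance, for all $t\in\tilde I$ we have
\begin{equation}\label{exc}
\int_0^1\Big(\tilde\psi_t^2+\Big(\tilde\psi_r-\frac{|G(\tilde\psi)|}{r}\Big)^2\Big)r\,dr\le\de .
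\end{equation}
Assume $\de\le1$. Then $\|\tilde\psi_r(t)\|_{L^2(1/2,1)}\le L$, with $L$ depending only on $b$. For (WM) the constant $L$ is absolute, by \eqref{exc} and the bound $|G|\le2$.

Let $t\in J:=\tilde I\cap[-T,T]$. By \eqref{exc},
\[
\|\tilde\psi(t)-\tilde\psi(0)\|_{L^2(1/2,1)}\lesssim T\sqrt\de .
\]
The one-dimensional Gagliardo--Nirenberg inequality then yields
\[
|\tilde\psi(t,1)-q_+-d_1|^2\lesssim T^2\de+LT\sqrt\de .
\]
Choose $\de\le\de_0/2$ so small that the left side is at most $d_1^2/4$. By \eqref{bog} and \eqref{exc}, for all $t\in J$ we then have
\[
\tilde\psi(t,1)\ge q_++d_1/2,\qquad\E_0^1(\tilde\psi(t))\le\de+\E_{q_++2d_1}\le\E(Q)+\de_0 .
\]
Theorem~\ref{local} applies on $J$ and gives $|J|\le T/2$. Since $0\in J$, this forces $J=\tilde I$. Hence $|I|\le Tr_0/2$, which proves both theorems.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOS} Bizo\'n, P., Ovchinnikov, Yu.~N., Sigal, I.~M. {\em Collapse of an instanton}. Nonlinearity 17 (2004), 1179--1191.

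\bibitem{CD} Chang, K.-C., Ding, W.-Y. {\em A result on the global existence for heat flows of harmonic maps from $D^2$ into $S^2$}. In: Nematics (Orsay, 1990), Kluwer, Dordrecht, 1991, 37--47.

\bibitem{CDY} Chang, K.-C., Ding, W.-Y., Ye, R. {\em Finite-time blow-up of the heat flow of harmonic maps from surfaces}. J.\ Differential Geom.\ 36 (1992), 507--515.

\bibitem{Co} C\^ote, R. {\em Instability of nonconstant harmonic maps for the $(1+2)$-dimensional equivariant wave map system}. Int.\ Math.\ Res.\ Not.\ 2005, no.~57, 3525--3549.

\bibitem{CKM} C\^ote, R., Kenig, C., Merle, F. {\em Scattering below critical energy for the radial 4D Yang--Mills equation and for the 2D corotational wave map system}. Comm.\ Math.\ Phys.\ 284 (2008), 203--225.

\bibitem{HK} Hwang, S., Kim, K. {\em Construction of infinite time bubble tower solutions to critical wave maps equation}. Preprint 2026, arXiv:2603.01793.

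\bibitem{J} Jendrej, J. {\em Construction of two-bubble solutions for energy-critical wave equations}. Amer.\ J.\ Math.\ 141 (2019), 55--118.

\bibitem{JK} Jendrej, J., Krieger, J. {\em Concentric bubbles concentrating in finite time for the energy critical wave maps equation}. Preprint 2025.

\bibitem{JL1} Jendrej, J., Lawrie, A. {\em Two-bubble dynamics for threshold solutions to the wave maps equation}. Invent.\ Math.\ 213 (2018), 1249--1325.

\bibitem{JL2} Jendrej, J., Lawrie, A. {\em Soliton resolution for energy-critical wave maps in the equivariant case}. J.\ Amer.\ Math.\ Soc.\ 38 (2025), 783--875.

\bibitem{JYZ} Jendrej, J., Yin, Y., Zhao, L. {\em Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}. Preprint 2026, arXiv:2607.04952.

\bibitem{KP} Krieger, J., Palacios, J.~M. {\em Long finite time bubble trees for two co-rotational wave maps}. Preprint 2026, arXiv:2602.22825.

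\bibitem{KST} Krieger, J., Schlag, W., Tataru, D. {\em Renormalization and blow up for charge one equivariant critical wave maps}. Invent.\ Math.\ 171 (2008), 543--615.

\bibitem{KST2} Krieger, J., Schlag, W., Tataru, D. {\em Renormalization and blow up for the critical Yang--Mills problem}. Adv.\ Math.\ 221 (2009), 1445--1521.

\bibitem{Le} Lemaire, L. {\em Applications harmoniques de surfaces riemanniennes}. J.\ Differential Geom.\ 13 (1978), 51--78.

\bibitem{RR} Rapha\"el, P., Rodnianski, I. {\em Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}. Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ 115 (2012), 1--122.

\bibitem{RSz} Rapha\"el, P., Szeftel, J. {\em Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}. J.\ Amer.\ Math.\ Soc.\ 24 (2011), 471--546.

\bibitem{RS} Rodnianski, I., Sterbenz, J. {\em On the formation of singularities in the critical $O(3)$ $\sigma$-model}. Ann.\ of Math.\ 172 (2010), 187--242.

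\bibitem{Sa} Samuelian, D. {\em Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$}. Preprint 2026, arXiv:2606.24555.

\bibitem{SSTZ} Schlatter, A., Struwe, M., Tahvildar-Zadeh, A.~S. {\em Global existence of the equivariant Yang--Mills heat flow in four space dimensions}. Amer.\ J.\ Math.\ 120 (1998), 117--128.

\bibitem{STZ} Shatah, J., Tahvildar-Zadeh, A.~S. {\em On the Cauchy problem for equivariant wave maps}. Comm.\ Pure Appl.\ Math.\ 47 (1994), 719--754.

\bibitem{St} Struwe, M. {\em Equivariant wave maps in two space dimensions}. Comm.\ Pure Appl.\ Math.\ 56 (2003), 815--823.

\end{thebibliography}

\end{document}
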